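\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{defn*}{Definition}
\newenvironment{rem}{\begin{trivlist}\item[]{\it Remark.}}{\end{trivlist}}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\G}{\mathfrak G}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Kh}{\widehat K}
\newcommand{\tD}{\widetilde\Delta}
\newcommand{\tX}{\widetilde X}
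\newcommand{\tY}{\widetilde Y}
\newcommand{\Mbar}{\overline M}
\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\def\BT/{B\"acklund transformation}
\def\MA/{Monge-Amp\`ere}

\begin{document}
\title[Lax Pairs and B\"acklund Transformations]{Lax Pairs, Spectral Curves and B\"acklund Transformations for Nonlinear Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37K35, 37K10; Secondary 35L70, 58A15, 14H70}
\keywords{B\"acklund transformations, Lax pairs, hyperbolic exterior differential systems, spectral curves}

\begin{abstract}
We prove that an essential Lax pair for a hyperbolic system with two families of characteristics always comes from a compact algebraic curve, and that the rank of its Lie algebra is at most twice the number of unknown functions. For one unknown function, the marked curve is a complete invariant under \BT/s. Second-order equations fall into exactly seven families, one of which contains no \MA/ equation.
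\end{abstract}
\maketitle

\section{Introduction}

The familiar parametric \BT/s come from Lax pairs, that is, from families of connections that are flat on every solution of a given PDE. For the sine-Gordon equation $u_{xy}=\sin u$ one may take
\begin{equation}\label{SG}
\alpha_\lambda=\begin{pmatrix} iu_x/2&\lambda\\ \lambda&-iu_x/2\end{pmatrix}dx+\frac1{4\lambda}\begin{pmatrix}0&e^{-iu}\\ e^{iu}&0\end{pmatrix}dy .
\end{equation}
The ratio of the two components of a parallel section satisfies a pair of Riccati equations, which amount to B\"acklund's transformation with its parameter. The Tzitz\'eica equation $u_{xy}=e^u-e^{-2u}$ has a similar Lax pair in $3\times3$ matrices \cite{Mik}.

Clelland and Ivey \cite{CI} related Darboux integrability to the existence of a \BT/ to the wave equation. They closed by asking which equations have auto-\BT/s, and when a transformation can carry a parameter. Here we classify the hyperbolic equations for which such a parameter is supplied by a Lax pair with values in a simple Lie algebra.

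In both examples above, $\lambda$ ranges over a compact curve, the two halves of the Lax pair have their poles at different points, and the matrices are small. Nothing in the definition of a Lax pair requires any of this. Our first result says that it is all forced, for any number of unknown functions.

\begin{thm}\label{thm1}
Let $M$ be a hyperbolic system of type $(p,q)$ with an {\em essential} Lax pair $\alpha_\lambda$, with values in a simple Lie algebra $\g$ and holomorphic for $\lambda$ in a disc.

(i) In a suitable frame, and for generic $m\in M$, the Lax pair is rational on a compact Riemann surface $\Sigma_m$.

(ii) Along the first characteristic distribution it has between $1$ and $p$ poles on $\Sigma_m$, and along the second between $1$ and $q$. No pole is shared.

(iii) $\rank\g\le2\min(p,q)$. The same bound holds for the sum of the ranks of any collection of inequivalent essential Lax pairs of $M$.
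\end{thm}

We now define the terms. Everything in this paper is local and complex analytic; real-analytic equations are to be complexified.

\begin{defn*}
A {\em hyperbolic system of type $(p,q)$}, where $p,q\ge1$, is a connected manifold $M$ with distributions $\Delta_1,\Delta_2$ of ranks $p+1,q+1$, such that
$$\Delta_1\cap\Delta_2=0,\qquad[\Delta_1,\Delta_2]\subset\Delta_1+\Delta_2,$$
and $\Delta_1+\Delta_2$ is bracket-generating. Its {\em solutions} are the surfaces whose tangent planes meet each $\Delta_i$ in a line.
\end{defn*}

A system $u^a_{xy}=f^a(x,y,u,u_x,u_y)$ for $p$ functions has type $(p,p)$. Systems of type $(1,1)$ are hyperbolic exterior differential systems of class $\dim M-4$ in the sense of \cite{BGH,CI}. A hyperbolic second-order equation for one function gives such a system with $\dim M=7$, and a \MA/ equation also gives one with $\dim M=5$.

The {\em prolongation along $\Delta_1$} is the bundle $\mathbb P(\Delta_1)\to M$. Its first distribution is the tautological one. Its second is the lift of $\Delta_2$ given by the partial connection $(Y,X)\mapsto[Y,X]\bmod\Delta_2$ on $\Delta_1$. By a {\em prolongation} we mean an open subset of any finite sequence of such steps, along either distribution.

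\begin{defn*}
An {\em integrable extension} is a submersion of hyperbolic systems whose differential maps each $\Delta_i$ isomorphically onto $\Delta_i$. A {\em \BT/} between $M$ and $\Mbar$ is a system that is an integrable extension both of a prolongation of $M$ and of a prolongation of $\Mbar$.
\end{defn*}

Thus the order and the fiber dimensions are arbitrary. We do not require the two fibrations to be transverse.

\begin{defn*}
A {\em Lax pair} is a holomorphic family $\alpha_\lambda$ of $\g$-valued 1-forms on a prolongation of $M$ whose curvature vanishes on $\Delta_1\times\Delta_2$. Only its restriction to $\Delta_1+\Delta_2$ matters. It is {\em essential} if no gauge transformation, holomorphic in $\lambda$ and defined on a prolongation,
\begin{itemize}
\item[(L1)] reduces it to a proper subalgebra of $\g$ (which may depend on $\lambda$),
\item[(L2)] makes it independent of $\lambda$, or
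\item[(L3)] makes it vanish on $\Delta_1$ or on $\Delta_2$.
\end{itemize}
\end{defn*}

Conditions (L1) and (L2) are the usual ones. In type $(1,1)$, condition (L3) follows from (L1) unless the system is Darboux semi-integrable at some order (see \S2).

The precise meaning of Theorem \ref{thm1} is as follows. Let $K$ be the field of meromorphic functions on $M$. We construct a field $F$ of functions of $(m,\lambda)$ which is a function field in one variable over $K$. We also construct a Lie algebra $\G$ of $\g$-valued functions which is a form of $\g$ over $F$ and is stable under covariant differentiation. A {\em pole} along $\Delta_i$ is a point of the curve at which covariant differentiation along $\Delta_i$ preserves no lattice in $\G$. Two Lax pairs are {\em equivalent} if their algebras $\G$ are $K$-isomorphic, compatibly with covariant differentiation.

For one unknown function we obtain a complete classification.

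\begin{defn*}
A {\em spectral datum of type $A_1$} is a compact Riemann surface $\Sigma$ with two distinct marked points $P_1,P_2$. A datum {\em of type $A_2$} has in addition a double cover $\Sigma'\to\Sigma$ whose branch points include $P_1$ and $P_2$. For type $A_1$ we put $\Sigma'=\Sigma$.
\end{defn*}

\begin{thm}\label{thm2}
Consider systems of type $(1,1)$ that have an essential Lax pair.

(i) The Lax pair is unique up to equivalence, and $\g$ is $\fsl_2$ or $\fsl_3$. It determines a spectral datum, of type $A_1$ or $A_2$ respectively, which does not depend on $m$.

(ii) Every spectral datum occurs. Every such system has a prolongation that is an integrable extension of a model system, constructed in \S4 on a moduli space of bundles over $\Sigma$.

(iii) Two such systems are linked by a \BT/ if and only if their spectral data are isomorphic.
\end{thm}

\begin{thm}\label{thm3}
A spectral datum comes from a hyperbolic second-order equation for one function of two variables if and only if $\Sigma'$ has genus at most $2$. This gives the seven families listed in \S5.3. Every datum in the first six families comes from a \MA/ equation, and no datum in the seventh does. Only three of the families can come from equations $u_{xy}=f(x,y,u,u_x,u_y)$.
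\end{thm}

We next compare these results with earlier work. Zhiber and Shabat \cite{ZS} classified the equations $u_{xy}=f(u)$ with higher symmetries. Meshkov and Sokolov \cite{MS} and Garifullin \cite{Gar} treated $u_{xy}=f(u,u_x,u_y)$ with symmetries of orders three and five. Those classifications fix the form of the equation and restrict its symmetries. Marvan \cite{Mar} studied when a given zero-curvature representation admits a parameter. For evolution equations, Igonin \cite{Ig} and Igonin and Manno \cite{IM} used generalized Wahlquist-Estabrook algebras \cite{WE} to obstruct \BT/s. The idea that a spectral curve should be a B\"acklund invariant comes from their work.

The passage from curves to equations is well established. Our models belong to the framework of Krichever \cite{Kr} and of Ben-Zvi and Frenkel \cite{BF}, and their local structure is that of Drinfeld and Sokolov \cite{DS}; see also \cite{CY}. What we prove is the converse, starting from an arbitrary analytic Lax pair. The two main steps are a dimension count modeled on Burchnall and Chaundy \cite{BC}, and an inequality which bounds the singularities of the Lax pair by the number of unknown functions. The rank bound then rests on a theorem of Kamgarpour \cite{Kam}, applied as in \cite{KS}.

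In \S2 we introduce the holonomy algebras of a Lax pair. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in \S3, \S4 and \S5 respectively. In \S6 we describe some questions that remain open.

\section{Holonomy algebras for Lax pairs}

We replace $M$ by the prolongation on which the Lax pair is defined, and shrink it whenever convenient. Put $d=\dim\g$ and $\ell=\rank\g$. Let $\Kh$ be the field of meromorphic functions of $(m,\lambda)$. Since $K$ is the field of constants of $\di/\di\lambda$, it is algebraically closed in $\Kh$, and linear dependence over $K$ is decided by Wronskians. Hence the dimensions below do not change when we shrink $M$ or extend scalars to the function field of a manifold fibered over $M$.

\subsection{Two filtrations}
For a meromorphic section $X$ of $\Delta_1+\Delta_2$, let $\tX=X+\alpha(X)$ be its {\em lift}. We bracket lifts as first-order operators on $\g\otimes\Kh$, and call an operator {\em vertical} if its vector field part is zero. Let $\tD_i$ be the space of lifts of $\Delta_i$. The Lax condition says that $[\tD_1,\tD_2]\subset\tD_1+\tD_2$.

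Let $\T_i^a$ be the $K$-span of the brackets of at most $a$ elements of $\tD_i$, and let $\T_i=\bigcup_a\T_i^a$. Then
\begin{equation}\label{filt}
[\T_1^a,\T_2^b]\subset\T_1^a+\T_2^b\qquad(a,b\ge1).
\end{equation}
This follows by induction on $a+b$. For example, if $\rho\in\T_1^a$, $\tY\in\tD_2$ and $\tau\in\T_2^{b-1}$, apply the cases $(a,1)$ and $(a,b-1)$ to
$[\rho,[\tY,\tau]]=[[\rho,\tY],\tau]+[\tY,[\rho,\tau]]$.

In particular, $\T=\T_1+\T_2$ is closed under brackets. The {\em holonomy algebras} $\h,\h_1,\h_2\subset\g\otimes\Kh$ consist of the vertical elements of $\T,\T_1,\T_2$. They are Lie algebras over $K$. Sending $\tau_1-\tau_2$, with $\tau_i\in\T_i$, to the vector field part of $\tau_1$ gives
\begin{equation}\label{quot}
\h/(\h_1+\h_2)\cong\Delta_1^\infty\cap\Delta_2^\infty,
\end{equation}
where $\Delta_i^\infty$ is the integrable distribution generated by $\Delta_i$.

Let $V^{a,b}$ be the finite-dimensional space of vertical elements of $\T_1^a+\T_2^b$, and let $V^a=\bigcup_bV^{a,b}$. Then $\h=\bigcup_aV^a$, and \eqref{filt} gives
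\begin{equation}\label{Vs}
[\h_1\cap\T_1^c,V^{a,b}]\subset V^{a+c,b},\qquad[\T_2,V^a]\subset V^a,\qquad\dim V^a/\h_2<\infty .
\end{equation}

\subsection{The field attached to a subalgebra}
Call a subspace of $\g\otimes\Kh$ {\em full} if it spans $\g\otimes\Kh$ over $\Kh$. For a full $K$-subalgebra $\fa$, let $A$ be the unital associative $K$-algebra generated by $\ad\fa$. Let $Z(\fa)\subset\Kh$ be the ring of scalar operators in $A$, and $F(\fa)$ its field of fractions. Every nonzero ideal of $\fa$ is a full $Z(\fa)$-module.

\begin{lemma}\label{forms}
Write $Z=Z(\fa)$ and $F=F(\fa)$.

(a) $F\fa$ has dimension $d$ over $F$, and $\fa$ lies in a finitely generated $Z$-module.

(b) If $\fa$ has a nonzero finite-dimensional ideal, then $\dim_K\fa=d$. If $\fa$ is infinite-dimensional, then $Z$ contains an element transcendental over $K$.

(c) Let $\fa'\subset\fa$ be a full infinite-dimensional subalgebra such that $\fa/\fa'$ is a union of finite-dimensional $\fa'$-modules. Then $F(\fa')=F$ and $F\fa'=F\fa$. If $\fa$ is infinite-dimensional, this applies to every subalgebra of finite codimension.
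\end{lemma}

\begin{proof}
By Burnside's theorem $A$ spans the $d\times d$ matrices over $\Kh$. It is therefore a prime ring with a polynomial identity, and its center is $Z$. By the Posner-Rowen theorem \cite{Row}, $FA$ is a central simple $F$-algebra, necessarily of dimension $d^2$. So $F\fa$ is a direct sum of minimal ideals. Two nonzero ideals are full and cannot commute, so $F\fa$ is simple. The commutant of $FA$ is the centroid of this simple Lie algebra. It is commutative, hence equal to $F$. Thus $FA=\operatorname{End}_F(F\fa)$ and $\dim_FF\fa=d$.

Choose a basis of $F\fa$, and $z\ne0$ in $Z$ such that all the matrices $zE_{ij}$ lie in $A$. For $a\in A$, the operator $\sum_k(zE_{ki})a(zE_{jk})$ is the scalar $z^2a_{ij}$. So the entries of $\ad\fa$ lie in $z^{-2}Z$, which proves (a).

If $Z$ is algebraic over $K$, then $Z=K$ and $\dim_K\fa=d$. This is the case when $Z$ preserves a nonzero finite-dimensional space, so (b) follows.

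In (c), $F(\fa')\subset F$. Since $Z(\fa')$ is infinite-dimensional, each element of $\fa$ is multiplied into $\fa'$ by a nonzero element of $Z(\fa')$. So $\fa\subset F(\fa')\fa'$, which gives $F\subset F(\fa')$. Finally, a subspace of finite codimension meets $Z\xi$ nontrivially for each $\xi\ne0$ in $\fa$, and so it is full.
\end{proof}

\subsection{The generic characteristic}
Let $X_0,\dots,X_p$ be a frame of $\Delta_1$. Let $M_n$ be the $n$-fold prolongation along $\Delta_1$, with the usual fiber coordinates $r^a_j$ ($1\le a\le p$, $0\le j<n$). Let $K_\infty$ be the union of the function fields of the $M_n$. Covariant differentiation along the generic characteristic curve is the operator
$$\delta=D+\sum r^a_{j+1}\frac{\di}{\di r^a_j},\qquad D=\tX_0+\sum r_0^a\tX_a .$$
The lifts $\widehat Y_j$ of a frame of $\Delta_2$ to this tower satisfy
\begin{equation}\label{tower}
[\delta,\widehat Y_j]=c_j\delta+\textstyle\sum_k c_{jk}\widehat Y_k,\qquad c_j,c_{jk}\in K_\infty .
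\end{equation}

\begin{lemma}\label{generic}
(a) A $K_\infty$-subspace that is stable under $\delta$ and all but finitely many $\di/\di r^a_j$ is stable under all the $\di/\di r^a_j$ and all the $\tX_a$.

(b) The dimension of $\sum_{j\le n}\delta^j(K_\infty\h_2)$ modulo $K_\infty\h_2$ is at most $pn+O(1)$.

(c) If $\xi$ lies in the algebra $\h_2$ of $M_n$, then $\delta^j\xi\in K_\infty V^1$ for $j\le n$.
\end{lemma}

\begin{proof}
Part (a) follows from $[\di/\di r^a_{j+1},\delta]=\di/\di r^a_j$ and $[\di/\di r^a_0,\delta]=\tX_a$.

For (b), let $\delta$ act on $K_\infty\otimes_K\T$ by differentiating coefficients and bracketing with the $\tX_a$. Put $E=K_\infty\T_2+K_\infty D$. We have $\delta D=\sum r_1^a\tX_a$, so by \eqref{filt} the space $\delta E$ lies in $E+\langle\tX_1,\dots,\tX_p\rangle$. Thus each application of $\delta$ adds at most $p$ dimensions to $E$. It remains to note that $K_\infty\h_2$ has finite codimension in $E$.

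For (c), let $E_\infty$ be the span of $\delta$, the $\widehat Y_j$, and all brackets of the $\widehat Y_j$. By \eqref{tower} it is stable under $\ad\delta$. Discarding the $\di/\di r$ terms maps it into $E$. It contains an element $\xi+\sum_{i\ge n}c^a_i\,\di/\di r^a_i$. Each bracket with $\delta$ lowers the least index $i$ by at most one. So for $j\le n$, the $j$-fold bracket is $\delta^j\xi$ plus $\di/\di r$ terms. Hence $\delta^j\xi$ is a vertical element of $E$.
\end{proof}

\begin{prop}\label{ess}
A Lax pair is essential if and only if $\h_1$ and $\h_2$ are full and infinite-dimensional. In that case its pullback to a prolongation or integrable extension $B$ is essential. If $K_B$ is the function field of $B$, then the algebra $\h_i$ of $B$ has finite codimension in $K_B\h_i$.
\end{prop}

\begin{proof}
Suppose the Lax pair is essential. If $\h$ were not full, the Frobenius theorem applied to $\T$ would reduce $\alpha$ to a proper subalgebra. If $\dim_K\h=d$, then a basis of $\h$ with constant structure constants would give a gauge in which $\alpha$ is independent of $\lambda$. So $\h$ is full, and by Lemma \ref{forms}(b) it has no nonzero finite-dimensional ideal. By (L3) and the Frobenius theorem, the algebra $\h_2$ of each $M_n$ is nonzero.

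Suppose $\h_2$ is finite-dimensional. Then so is $V^1$. The spaces
$$U_n=\{\xi:\ \xi,\delta\xi,\dots,\delta^n\xi\in K_\infty V^1\}$$
decrease, and they are nonzero by Lemma \ref{generic}(c). They stabilize at a nonzero $\delta$-stable space, which involves only finitely many of the $r^a_j$. By Lemma \ref{generic}(a), this space is defined over $K$ and stable under $\tD_1$. Let $U$ be the largest $\tD_1$-stable subspace of $V^1$. Then $U+[\tD_2,U]$ lies in $V^1$ and is $\tD_1$-stable, by \eqref{filt}. So $U$ is $\T$-stable. It is thus a nonzero finite-dimensional ideal of $\h$, a contradiction.

Hence $\h_2$ is infinite-dimensional. Now $\delta$ maps $K_\infty\h_2$ into $K_\infty V^1$, in which it has finite codimension. So for each $n$ there is $\xi\ne0$ with $\xi,\dots,\delta^n\xi\in K_\infty\h_2$. We repeat the last paragraph over $\Kh$, with $\Kh\h_2$ in place of $V^1$. This gives a nonzero $\T$-stable subspace of $\Kh\h_2$. It is an ideal of $\g\otimes\Kh$, so $\h_2$ is full. The same holds for $\h_1$.

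Conversely, suppose both $\h_i$ are full and infinite-dimensional. Discarding components along the fibers of $B\to M$ maps the algebra $\T_i$ of $B$ onto $K_B\T_i$. Within the preimage of $K_B\h_i$, the vertical elements are those for which these finitely many components vanish. This gives the last assertion. By Lemma \ref{forms}(c), the algebras of $B$ are again full and infinite-dimensional. That rules out each of the three reductions on every prolongation.
\end{proof}

\begin{rem}
Suppose that the type is $(1,1)$ and $\alpha$ vanishes on $\Delta_2$. By \eqref{tower}, the ratios of the components of $\alpha(\delta)$ are first integrals of $\Delta_2$. If they are constant, then $\alpha$ is abelian. If $\Delta_2$ has only one independent first integral $x$ on the tower, then $\alpha=A(x,\lambda)\,dx$, which can be gauged away. So given (L1), condition (L3) can fail only for Darboux semi-integrable systems.
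\end{rem}

\section{Proof that the spectral parameter is algebraic}

Fix an essential Lax pair, and put $Z_i=Z(\h_i)$, $F=F(\h)$ and $\G=F\h$. By \eqref{Vs} and Lemma \ref{forms}(c), each $Z_i$ has field of fractions $F$, and each $\h_i$ spans $\G$. Since $\T$ normalizes $\h$, it acts by derivations on $F$ and $\G$. Likewise $\T_i$ preserves $Z_i$. Passing to a prolongation or an integrable extension changes $F$ and $\G$ only by extension of scalars, by Proposition \ref{ess} and Lemma \ref{forms}(c).

\subsection{The curve}
For a place $P$ of $F/K$, let $\G_P$ be the completion of $\G$. A subspace is {\em bounded} if it lies in a lattice, and {\em open} if it contains one. Let $S_i$ be the set of places at which some element of $Z_i$ has a pole.

\begin{prop}\label{curve}
$F$ is a function field in one variable over $K$. The sets $S_1,S_2$ are nonempty and disjoint, and $\h_i$ is bounded at every place outside $S_i$. The algebra $\h$ is dense in $\G_P$ for each $P\in S_1\cup S_2$.
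\end{prop}

\begin{proof}
Let $f\in Z_1$ be transcendental over $K$. By \eqref{Vs} there is $c$ such that $fV^{1,b}\subset V^{1+c,b}$ for all $b$. Let $U$ be a complement of $V^1$ in $V^{1+c}$; it is finite-dimensional. For large $b$ we have $U\subset V^{1+c,b}$ and $\T_1^{1+c}\cap\T_2\subset\T_2^b$. The second inclusion gives $V^{1+c,b}\cap V^1=V^{1,b}$. Therefore
\begin{equation}\label{key}
fV^{1,b}\subset V^{1,b}+U\qquad\text{for all large $b$, with $U$ independent of $b$.}
\end{equation}
It follows that $\sum_{j\le n}f^jV^{1,b}$ has dimension at most $\dim V^{1,b}+n\dim U$. Letting $n\to\infty$, we see that $V^{1,b}$ has at most $\dim U$ elements independent over $K(f)$. The same is then true of $V^1$, which contains $Z_2\xi$ for any $\xi\in\h_2$. So $K(f)Z_2$ is a domain of finite dimension over $K(f)$. It is therefore a field, and equals $F$.

The sets $S_i$ are nonempty because $Z_i\ne K$. Suppose that $f$ has a pole at $P\in S_2$. Then $\h_2$ is unbounded at $P$. For large $b$, an element $\xi\in V^{1,b}$ with the highest pole at $P$ has a higher pole than any element of $U$, and $f\xi$ violates \eqref{key}. Hence $S_1\cap S_2=\emptyset$. Boundedness follows from Lemma \ref{forms}(a).

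Choose a finitely generated subalgebra of $Z_2$ with field of fractions $F$. It contains a nonzero ideal of its normalization. By the Chinese remainder theorem, its closure in the product of the completions at any finite subset of $S_1$ is open. Since $\h_2$ is a full $Z_2$-module,
\begin{equation}\label{open}
\text{the closure of $\h_2$ in $\textstyle\bigoplus_P\G_P$ is open and bounded,}
\end{equation}
where $P$ ranges over that subset. Multiplying by powers of an element of $Z_1$ with a pole at $P$ shows that $\h$ is dense in $\G_P$.
\end{proof}

\subsection{Counting singularities}
Let $k$ be an algebraic closure of $K_\infty$. We extend scalars from $K$ to $k$; all our derivations extend uniquely, and \eqref{open} remains valid. Let $P$ be a point over $S_1$, with local coordinate $t$, so that $\G_P$ is now a Lie algebra over $k((t))$. The derivations act continuously on it. We observe that
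\begin{equation}\label{nolattice}
\text{$\delta$ preserves no bounded open $k$-subspace of $\G_P$.}
\end{equation}
Indeed, such a subspace is defined by finitely many elements of $k$, so it is stable under almost all $\di/\di r^a_j$. By Lemma \ref{generic}(a) it is stable under $\T_1$, hence under $Z_1$. But $Z_1$ has a pole at $P$.

For a lattice $\Lambda\subset\G_P$, put $\Lambda_n=\sum_{j\le n}\delta^j\Lambda$. The map $\delta$ induces surjections $\Lambda_n/\Lambda_{n-1}\to\Lambda_{n+1}/\Lambda_n$. The dimensions of these quotients are therefore eventually equal to a constant $c_P$, and $c_P\ge1$ by \eqref{nolattice}.

Given finitely many points over $S_1$, choose lattices whose sum lies in the closure of $k\h_2$, as \eqref{open} allows. Lemma \ref{generic}(b) then gives the basic inequality
\begin{equation}\label{cond}
\sum_Pc_P\le p .
\end{equation}
In particular, there are at most $p$ points over $S_1$.

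\subsection{Local structure at a pole}
We first describe the two algebras that appear when $c_P=1$. Let $(\g,h)$ be $(\fsl_2,2)$ or $(\fsl_3,6)$. Up to conjugacy, there is one automorphism $w$ of the root system that permutes the $h$ roots cyclically. Lift it to an automorphism $\sigma$ of $\g$ preserving a Cartan subalgebra; then $\sigma$ has order $h$. Let $\tau^h=t$, and let
$$\fl=\widehat{\textstyle\bigoplus}_j\,\fl_j\subset\g\otimes\C((\tau))$$
be the associated twisted loop algebra, where $\fl_j$ is $\tau^j$ times the $e^{2\pi ij/h}$-eigenspace of $\sigma$. It is the loop algebra of type $A_1^{(1)}$ or $A_2^{(2)}$ in its principal grading \cite{Kac}.

Write $\fl=\fs\oplus\fr$, where $\fs$ comes from the Cartan subalgebra and $\fr$ from the root spaces. Each $\fr_j$ is a line. The space $\fs_j$ is a line when $j\equiv\pm1\bmod h$, and is zero otherwise. We have $[\fs_i,\fr_j]=\fr_{i+j}$ whenever $\fs_i\ne0$, and $\fr$ generates $\fl$. Fix a generator $\eps$ of $\fs_{-1}$.

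\begin{prop}\label{local}
For any choice of lattice, $c_P\ge\ell/2$. If $c_P=1$, then $\delta t\in tk[[t]]$ and $\g$ is $\fsl_2$ or $\fsl_3$. In that case $\G_P$ is isomorphic to $\fl$, with scalars extended to $k((t))$, in such a way that
\begin{equation}\label{normal}
\delta=\di+\ad s,\qquad s\in a\eps+\fs_{\ge1},\quad 0\ne a\in k,
\end{equation}
where $\di$ is the action of $\delta$ on coefficients.
\end{prop}

\begin{proof}
{\em Case 1: the pole moves.} Suppose $\delta t$ has order $1-e$, with $e\ge1$. The derivation $(\delta t)^{-1}\delta$ preserves $k[[t]]$ and sends $t$ to $1$. By Taylor's formula its kernel is a coefficient field $k'\cong k$. So $k((t))=k'((t))$, and $\delta=d/dz$ for a series $z$ of order $e$.

Thus $\G_P$ is a differential module of rank $ed$ over $k'((z))$, and the $\Lambda_n$ are $k'[[z]]$-lattices. Their relative dimensions over $k$ and over $k'$ agree, as one sees by filtering by powers of $t$. We use the formal index theorem \cite{Del,GL,Mal}: for lattices $\Lambda'\subset\Lambda''$ in a differential module, with $\delta\Lambda'\subset\Lambda''$, the index of $\delta:\Lambda'\to\Lambda''$ equals
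$$\text{rank}+\text{irregularity}-\dim\Lambda''/\Lambda'.$$
Take $\Lambda''=\Lambda_n$ with $n$ large, and $\Lambda'=\Lambda_n\cap\delta^{-1}\Lambda_n$, which has codimension $c_P$. We find that $\mathfrak c=\ker\delta$ has dimension at least $ed-c_P$ over $k'$.

A basis of $\mathfrak c$ is independent over $k'((t))$, so $\dim\mathfrak c\le d$. If $e\ge2$, this gives $c_P\ge d$. If $e=1$, then $\mathfrak c$ spans a subalgebra of $\G_P$. This subalgebra is proper, since otherwise $k[[t]]\mathfrak c$ would contradict \eqref{nolattice}. A proper subalgebra of a simple Lie algebra has codimension at least the rank, so $c_P\ge\ell$.

If $c_P=1$, then $\g=\fsl_2$ and $\mathfrak c$ spans a Borel subalgebra. So $\mathfrak c$ contains two members of an $\fsl_2$-triple. They determine the third member, which is therefore also killed by $\delta$. This is a contradiction, so $c_P\ge\max(2,\ell)$ in Case 1.

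\smallskip
{\em Case 2: $\delta t\in tk[[t]]$.} We apply the formal decomposition theorem of Hukuhara and Turrittin (see \cite[Ch.~VII]{Was} or \cite[Ch.~6]{Ked}). Its proof, by a cyclic vector, shearing and splitting, uses only that $\delta$ preserves the powers of the maximal ideal. After adjoining a root $\tau$ of $t$, there is a unique $\delta$-stable decomposition
$$\G_P\otimes k((\tau))=\textstyle\bigoplus_\omega W_\omega,\qquad\omega\in\tau^{-1}k[\tau^{-1}],$$
such that $\delta-\omega$ preserves a lattice in $W_\omega$. It is compatible with tensor products, so $[W_\omega,W_{\omega'}]\subset W_{\omega+\omega'}$.

The operator equal to $\omega$ on $W_\omega$ is therefore a Galois-invariant semisimple derivation. Write it as $\ad S$, and choose a Cartan subalgebra of $\G_P$ containing $S$. Computing with a lattice adapted to the decomposition, we get
$$c_P=\sum_{\text{roots }\gamma}\bigl(\text{order of the pole of $\gamma(S)$, measured in $t$}\bigr).$$

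Let $x\,t^{-a/b}$ be the leading term of $S$, with $a/b$ in lowest terms. Let $N$ be the number of roots with $\gamma(x)\ne0$, so that $c_P\ge Na/b$. A generator of the Galois group acts on the roots by an automorphism $w$. The vector $x$ is an eigenvector of $w$, and its eigenvalue is a primitive $b$th root of unity.

Kamgarpour's theorem \cite{Kam} states that if an element of the Weyl group has an eigenvector whose eigenvalue is a primitive $b'$th root of unity, then at least $b'\ell$ roots are nonzero on that vector. Now $w^e$ lies in the Weyl group for some $e\le2$, or for some $e\le3$ in type $D_4$. Hence $N\ge b\ell/e$ and $c_P\ge\ell/e$. Since $c_P$ is an integer, $c_P\ge\ell/2$ in all types.

Suppose that $c_P=1$. The $w$-orbit of a root with $\gamma(x)\ne0$ has length divisible by $b$. So $a=1$, these roots form a single orbit of length $b$, and their values on $x$ are distinct. If some root vanished on $x$, then by irreducibility one such root could be added to a root of the orbit, giving two roots with the same value. So the orbit is the whole root system.

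The values of the roots on $x$ differ by roots of unity. If $\gamma+\gamma'$ is a root, then $\gamma'(x)/\gamma(x)$ must be a primitive cube root of unity. Thus each root can be added to at most two others. This fails in $A_3$, $B_2$ and $G_2$, and so in every irreducible root system except $A_1$ and $A_2$. Hence $b=h$, and $w$ permutes the roots cyclically.

The forms of $\g$ with a Cartan subalgebra on whose roots the Galois group acts through $w$ are classified by $H^1$ of a torus over $k((t))$. This group vanishes \cite[Ch.~III]{Ser}. So we may identify $\G_P$ with $\fl$, and the Cartan subalgebra $W_0$ with $\fs$. Since $\delta$ preserves $\fs$, it equals $\di+\ad s$ with $s\in\fs$. Each $\gamma(s-S)$ is regular, and $\fs_0=0$. This gives \eqref{normal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Part (i) is Proposition \ref{curve}. Since $S_i$ is finite, some $f\in Z_i$ has poles at all of its points. So $Z_i$ is a finite $K[f]$-module, and its normalization is the ring of functions regular outside $S_i$. By Seidenberg's theorem \cite{Sei}, a derivation of a Noetherian domain containing $\mathbb Q$ preserves its normalization. Hence at each $Q\notin S_i$, the lifts $\tD_i$ preserve the local ring $\cO_Q$ and the lattice $\cO_Q\h_i$. At a point of $S_i$ they preserve no lattice, because $Z_i$ preserves none. So $S_i$ is the set of poles along $\Delta_i$, and (ii) follows from \eqref{cond}. The bound $\ell\le2p$ follows from \eqref{cond} and Proposition \ref{local}, and $\ell\le2q$ by symmetry.

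Now consider two essential Lax pairs on the same system. Let $\fj_2\subset\fj\subset\G\oplus\G'$ be the holonomy algebras of their direct sum that correspond to $\h_2\subset\h$. They project onto those of each summand. Statements \eqref{Vs} and Lemma \ref{generic}(b) hold for them, since neither uses simplicity.

We claim that the two Lax pairs are equivalent if $\fj_2\cap\G=0$. In that case $\fj_2$ is the graph of a surjection $\h_2'\to\h_2$. By Lemma \ref{forms}(a), every nonzero ideal of $\h_2'$ has finite codimension. So the surjection is an isomorphism. It identifies $Z_2'$ with $Z_2$, and extends to an isomorphism $\G'\to\G$. By \eqref{Vs}, every element of $\fj$ is multiplied into $\fj_2$ by a nonzero element of $Z_2$, acting diagonally. So $\fj$ lies in the graph of this isomorphism. As $\fj$ is stable under covariant differentiation, the claim follows.

Finally, take the direct sum of several inequivalent Lax pairs. For $j\ne1$, the kernel of the $j$th projection of $\fj_2$ has nonzero image in the first summand, by the claim. An iterated bracket of these kernels is a nonzero ideal of the first algebra $\h_2$, contained in $\fj_2$. The same holds for each summand. So \eqref{open} holds for $\fj_2$, with $P$ ranging over the poles of all the summands. Hence so does \eqref{cond}, and (iii) follows. \qed

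\section{Proof that the spectral datum determines the system}

From now on the type is $(1,1)$. By \eqref{cond}, each $S_i$ is a single $K$-rational point $P_i$, with $c_{P_i}=1$. So $\g$ is $\fsl_2$ or $\fsl_3$. Since \eqref{cond} also holds for a direct sum of inequivalent Lax pairs, the Lax pair is unique up to equivalence.

\subsection{The spectral datum}
By Proposition \ref{local}, $\Delta_1$ preserves the maximal ideal at $P_1$. We know that $\Delta_2$ preserves the local ring there, and the lattice $\cO_{P_1}\h_2$. Suppose $Yt$ were a unit for some $Y\in\Delta_2$. Then $\tY$ would increase the order of every pole, measured against this lattice. Each $V^a$ is bounded and $\tY$-stable, so it would lie in the lattice. This contradicts the density of $\h$.

The same applies at $P_2$. Thus every vector field on $M$ preserves all the local rings of $F$, and the maximal ideals at $P_1$ and $P_2$. After shrinking $M$, the family of compact curves $\Sigma_m$ therefore has a flat holomorphic connection for which the $P_i$ are horizontal. So the family is a product $\Sigma\times M$, and the $P_i$ are constant.

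Let $\cL^\circ$ be the sheaf generated by $\h$ over $\Sigma\setminus\{P_1,P_2\}$. By \eqref{quot} and Lemma \ref{forms}(a) it is finitely generated, so it is a bundle of Lie algebras. It is preserved by $\T$, which contains a lift of every vector field. Integrating these lifts shows that $\cL^\circ$ is locally trivial along $M$.

For $\g=\fsl_3$, outer automorphisms have determinant $-1$. So the outer class of $\G$ is the double cover defined by the discriminant of the Killing form. This cover is independent of $m$, by local triviality. It is branched at each $P_i$, because $w$ is not in the Weyl group. This completes the proof of Theorem \ref{thm2}(i).

Every form of $\g$ over $\C(\Sigma)$ is quasi-split \cite[Ch.~III]{Ser}. So for generic $m$, the fiber of $\G$ is isomorphic to an algebra $\G_0$ over $\C(\Sigma)$ that depends only on the datum.

\subsection{The model systems}
Fix a datum, and local coordinates $t$ at $P_1$ and $P_2$. Both completions of $\G_0$ are isomorphic to $\fl$. For $n\ge0$ define lattices
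$$\fk_n=\fs_{\ge1}+\fr_{\ge n},\qquad\fk_n^+=\fs_{\ge-1}+\fr_{\ge n-1}.$$
The bracket rules of \S3.3 give the following facts.
\begin{itemize}
\item $\fk_n$ is a subalgebra, and it is the normalizer of $\fk_{n+1}$.
\item $\fk_n^+$ is a $\fk_n$-module, $\dim\fk_n^+/\fk_n=2$, and $\fk_n^+$ generates $\fl$.
\item $\fk_{n+1}^+=\C\eps+\fk_n$.
\end{itemize}
For $A_2^{(2)}$ there is one more pair of this kind. The root vectors $f_0,f_1$ that span $\fl_{-1}$ can be numbered so that $[f_0,[f_0,f_1]]=0$. We put $\fk_{-1}=\fp=\fl_{\ge0}+\C f_0$, a maximal parahoric subalgebra, and $\fk_{-1}^+=\fl_{\ge-2}$. The second fact above still holds.

A {\em structure of level $(n_1,n_2)$} is a finite collection $\cL$ of bundles of Lie algebras on $\Sigma$ with common generic fiber $\G_0$. We require that near $P_i$ they coincide, and are identified with $\fk_{n_i+1}$ by an isomorphism with $\fl$ (or with $\fp$, if $n_i=-1$). Let $\cN$ be the sheaf of elements of $\G_0$ that normalize all of them. Its stalk at $P_i$ is $\fk_{n_i}$. Let $\cN^+$ be obtained by enlarging these two stalks to $\fk_{n_i}^+$.

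We use the standard deformation theory of bundles on curves; see \cite[Ch.~18]{FB} and \cite{Hei}. If $H^0(\cN)=0$, then $\cL$ has a universal locally trivial deformation. Its base is a polydisc $\cS$ whose tangent spaces are the groups $H^1(\cN)$. Consider a lift of a vector field to a locally trivial family, regular except for poles at $P_1,P_2$. In a trivialization near $P_i$ it is the sum of the vector field and an $\fl$-valued {\em coefficient}. Up to sign, the classes of the coefficients in $\fl/\fk_{n_i}$ represent the Kodaira-Spencer class of the vector field, and every representative arises from a lift.

Assume that $H^0(\cN^+)=0$. Let $\Delta_i\subset T\cS$ be the image of $\fk^+_{n_i}/\fk_{n_i}$ at $P_i$. These are independent distributions of rank $2$. Each $X\in\Delta_i$ has a unique lift $\tX$ that is regular away from $P_i$ and has its coefficient there in $\fk^+_{n_i}$.

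\begin{prop}\label{model}
$\cS$ is a hyperbolic system, and each $\Delta_i$ is bracket-generating. The lifts define an essential Lax pair with the given spectral datum.
\end{prop}

\begin{proof}
Let $X\in\Delta_1$ and $Y\in\Delta_2$. Since $\fk_n^+$ is a $\fk_n$-module, $[\tX,\tY]$ is a lift of $[X,Y]$ whose coefficients lie in the $\fk^+_{n_i}$. So $[X,Y]\in\Delta_1+\Delta_2$, and $[\tX,\tY]$ is its lift. Trivializing the family over a small disc in $\Sigma$ gives a Lax pair.

The algebra $\fl$ acts by regluing on the space of points of $\cS$ equipped with a formal trivialization at $P_i$. This action lifts to the family over $\Sigma\setminus P_i$, and $\Delta_i$ pulls back to the span of $\fk^+_{n_i}$. As this subspace generates $\fl$, every polar part at $P_i$ occurs in $\T_i$. These polar parts span $H^1(\cN)$, because $\Sigma\setminus P_i$ is affine. So $\Delta_i$ is bracket-generating, and $\h_i=H^0(\Sigma\setminus P_i,\cN)$. This algebra is full and infinite-dimensional, and it is a module over the functions with poles only at $P_i$. The result follows from Proposition \ref{ess}.
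\end{proof}

Models exist for every datum. To see this, choose the isomorphism with $\fl$ at $P_1$ so that the Cartan subalgebra $\fs$ is not defined over $\C(\Sigma)$; an arbitrarily small perturbation achieves this. Every nonzero element of $\fs$ is regular, since $w$ is transitive on the roots. Therefore
\begin{equation}\label{transc}
\G_0\cap\fs=0 .
\end{equation}
The finite-dimensional spaces $H^0(\cN^+)$ decrease as $n_1$ grows, and by \eqref{transc} they eventually vanish.

\subsection{The map to a model}
Return to the given system $M$. A {\em marking} of level $(n_1,n_2)$, with $n_i\ge1$, is a locally trivial family over $M$ of structures of that level inside $\G$, with two properties:
\begin{itemize}
\item $\tD_i$ preserves the family away from $P_i$;
\item at $P_i$, the coefficients of $\tD_i$ lie in $\fk^+_{n_i}=\C\eps+\fk_{n_i-1}$, but not all in $\fk_{n_i-1}$.
\end{itemize}

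\smallskip\noindent{\em Step 1: some prolongation has a marking.}
Use the trivialization \eqref{normal} at $P_1$, and let $y_j$ be the $\fr$-component of the coefficient of $\widehat Y_j$. The $\fr$-component of \eqref{tower} is
$$\di y_j+[s,y_j]=\textstyle\sum_k c_{jk}y_k .$$
Since $\ad\eps$ is injective on $\fr$ and lowers degrees, the terms of lowest degree show that all $y_j$ vanish. So the coefficient of $\widehat Y_j$ lies in $\fs$. It lies in $\fs_{\ge1}$, because $\widehat Y_j$ preserves a lattice.

The variety of isomorphisms with $\fl$ is smooth, so this formal trivialization can be approximated to any order by an algebraic one. The latter involves finitely many elements of $k$. Hence it is holomorphic near $P_1$, over an open subset of some $M_n$. If the approximation is good enough, the coefficient of $\delta$ lies in $a\eps+\fk_1$ and those of the $\widehat Y_j$ lie in $\fk_1$. On $M_n$, the distribution $\Delta_1$ is spanned by the values of $\delta$ as $r_n$ varies. We do the same at $P_2$, and extend $\cL^\circ$ by the lattice $\fk_2$ at both points. This is a marking of level $(1,1)$.

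\smallskip\noindent{\em Step 2: raising the level.}
Put $n=n_1$, and suppose the coefficient map $\Delta_1\to\fk^+_n/\fk_n$ has rank one. Since $[\fr_n,\eps]=\fr_{n-1}$, a gauge transformation in $\exp\fr_n$ makes its image $\C\eps$. Then $\tD_1$ has coefficients in $\fk_{n+1}^+$. The $\fr_{n-1}$-component of the relation $[\tD_1,\tD_2]\subset\tD_1+\tD_2$ now shows that $\tD_2$ has coefficients in $\fk_{n+1}$. So we obtain a marking of level $(n+1,n_2)$.

After a prolongation along $\Delta_1$, the rank is always one. So levels can be raised at will by prolonging. If the rank was two before prolonging, it is two again after one raising, because the gauge transformation then depends nontrivially on the new fiber coordinate.

\smallskip\noindent{\em Step 3: $H^0(\cN^+)=0$ at high levels.}
After the level is raised, $\tD_1$ maps the new space $H^0(\cN^+)$ into the old one. This is because $[\fk^+_{n+1},\fk^+_{n+1}]\subset\fk^+_n$. If the two spaces are equal, they form a finite-dimensional $K$-subspace of $\G$ that is stable under $\T_1$, hence under $Z_1$. Such a subspace is zero. So the dimension drops at each step until it vanishes.

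\smallskip\noindent{\em Step 4: the Kodaira-Spencer map of a marking is onto.}
Since $\h$ is dense in $\G_{P_1}$, any polar part at $P_1$ is that of some element $\tau_1+\tau_2\in\h$, with $\tau_i\in\T_i$. The lift $\tau_2$ is regular at $P_1$, and $\tau_1$ is regular elsewhere. So the Kodaira-Spencer class of the vector field under $\tau_1$ is represented by the given polar part. These classes span $H^1(\cN)$.

\smallskip
Now fix a prolongation with a marking for which $H^0(\cN^+)=0$. Without prolonging further, raise both levels as long as possible. Each raising increases $\dim H^1(\cN)$ by one, and Step 4 bounds this by the dimension of the manifold. So the process stops, and then both coefficient maps have rank two. Near a generic point, the classifying map $\Phi$ to $\cS$ is a submersion that maps each $\Delta_i$ isomorphically onto $\Delta_i$. This proves Theorem \ref{thm2}(ii).

\subsection{B\"acklund transformations}
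Suppose $B$ is a \BT/ between $M$ and $\Mbar$. Both Lax pairs pull back to essential Lax pairs on $B$, with unchanged spectral data. By uniqueness they are equivalent, so the data are isomorphic.

Conversely, suppose the data are isomorphic. Replace the two systems by prolongations that are integrable extensions of models $\cS$ and $\overline\cS$. By Step 2 we may assume that the levels agree. Choose generic points of $M$ and $\Mbar$, and identify the generic fibers of both structures with $\G_0$.

At each $P_i$, the two trivializations differ by an automorphism of $\fl$. We may assume it is inner, because for $\fsl_3$ the automorphism $\sigma$ is outer and preserves every $\fs_j$ and $\fr_j$. The adjoint group of $\G_0$ is quasi-split, hence a rational variety over $\C(\Sigma)$. So it satisfies weak approximation. After changing one of the identifications with $\G_0$, the two trivializations therefore agree to high order at both points.

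The union of the two structures is then a structure of the same level. Its sheaf $\cN^+$ lies in both of the original ones, so it has a model $\cS'$. The forgetful maps $\cS'\to\cS$ and $\cS'\to\overline\cS$ are onto on $H^1(\cN)$ and isomorphisms on each $\Delta_i$. So they are integrable extensions. The fiber product
$$M\times_{\cS}\cS'\times_{\overline\cS}\Mbar$$
carries distributions $\Delta_1,\Delta_2$ that project isomorphically to those of each factor. A generic leaf of the distribution they generate is an integrable extension of both $M$ and $\Mbar$. This completes the proof of Theorem \ref{thm2}. \qed

\section{Second-order equations}

In this section $g$ is the genus of $\Sigma$, and for type $A_2$ we let $\beta$ be the number of branch points.

\subsection{Necessary conditions}
We first show that prolongation produces no new Lax pairs.

\begin{lemma}\label{descent}
An essential Lax pair on a prolongation of a system $M$ of type $(1,1)$ is locally gauge equivalent to one on $M$.
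\end{lemma}

\begin{proof}
It suffices to treat one prolongation along $\Delta_1$, with fiber coordinate $r$. Choose a gauge in which $\alpha(\di_r)=0$. For the lift $Y$ of a section of $\Delta_2$, the bracket $[\di_r,Y]$ is a multiple of $\di_r$. So $\alpha(Y)$ is independent of $r$.

Let $D$ be the lift of $X_0+rX_1$, and put $\xi=[\di_r,[\di_r,D]]=\di_r^2\,\alpha(X_0+rX_1)$. By the Jacobi identity, $[\tY,\xi]$ is a multiple of $\xi$ plus a combination of $\di_r$, $D$, $[\di_r,D]$ and $\tD_2$. These have independent vector field parts, so that combination is zero. Thus $\h_2$ preserves the line through $\xi$. Since $\h_2$ is full, $\xi=0$. So $\alpha(X_0+rX_1)$ is affine in $r$, and $\alpha$ descends.
\end{proof}

We may therefore work on $M$ itself, without prolonging. Extend $\cL^\circ$ to a bundle of Lie algebras $\cL$ whose stalks at $P_1$ and $P_2$ are generated by $\h_2$ and $\h_1$ respectively. By density, $\h/\h_2$ maps onto $\G_{P_1}/\cL_{P_1}$, and $\h/\h_1$ maps onto $\G_{P_2}/\cL_{P_2}$. So $H^1(\cL)$ is a quotient of
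$$(\h/\h_2\oplus\h/\h_1)/\h\cong\h/(\h_1+\h_2).$$
Let $\nu_Q$ be the order of vanishing at $Q$ of the discriminant of the Killing form of $\cL$. Then $\deg\cL=-\frac12\sum\nu_Q$. Riemann-Roch and \eqref{quot} give
\begin{equation}\label{RR}
d(g-1)+\tfrac12\sum_Q\nu_Q\ \le\ \rank(\Delta_1^\infty\cap\Delta_2^\infty).
\end{equation}
The right side is at most $7$ for a second-order equation, and at most $5$ for a \MA/ equation. For $u_{xy}=f(x,y,u,u_x,u_y)$ it is at most $3$, because $x$ and $y$ are characteristic invariants.

\subsubsection*{Type $A_1$}
Here $\nu_{P_1}$ is even. If it were zero, then $\cL_{P_1}$ would be a form of $\fsl_2[[t]]$, and $\h_2$ would map onto its reduction modulo $t$. All composition factors of the $\h_2$-module $\G_{P_1}/\cL_{P_1}$ would have dimension $3$. But by \eqref{filt}, the polar parts of $\tD_1$ form a nonzero submodule of dimension at most $2$. So $\nu_{P_1}\ge2$, and likewise $\nu_{P_2}\ge2$.

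The left side of \eqref{RR} is thus at least $3g-1$. Hence $g\le2$ for second-order equations, and $g\le1$ for $u_{xy}=f$.

\subsubsection*{Type $A_2$}
A lattice that is closed under brackets lies in a parahoric subalgebra, by the Bruhat-Tits fixed point theorem \cite{Tits}. At a branch point, a parahoric subalgebra is either maximal, with reductive quotient $\fsl_2$ and $\nu=5$, or an Iwahori subalgebra, with $\nu=7$. So the left side of \eqref{RR} is at least $8(g-1)+\frac52\beta$. This is at most $7$ only for
$$(g,\beta)=(0,2),\quad(0,4),\quad(1,2),\quad(0,6),$$
where its values are $-3$, $2$, $5$ and $7$. These are exactly the cases in which $\Sigma'$ has genus at most $2$. The last is impossible for a \MA/ equation.

For $u_{xy}=f$, the line $\Delta_1\cap\ker dx$ is invariant under $\Delta_2$. By \eqref{filt}, $\T/\T_2$ is filtered by quotients of tensor powers of $\Delta_1$. So all composition factors of the $\h_2$-module $\G_{P_1}/\cL_{P_1}$ are one-dimensional. Hence $\h_2$ cannot map onto the quotient $\fsl_2$ of a maximal parahoric subalgebra, and it lies in an Iwahori subalgebra. The same holds at $P_2$. This adds $2$ to the four values above, leaving only $(g,\beta)=(0,2)$.

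\subsection{Existence}
For $a,b\le0$, let $\cN[a,b]$ agree with $\cN$ away from the $P_i$, and have stalks $\fs_{\ge-1}+\fr_{\ge a}$ at $P_1$ and $\fs_{\ge-1}+\fr_{\ge b}$ at $P_2$.

\begin{lemma}\label{maxrank}
If $\chi(\cN[a,b])\le0$, then the structure and its trivializations at the $P_i$ can be deformed so that $H^0(\cN[a,b])=0$.
\end{lemma}

\begin{proof}
Arrange that \eqref{transc} holds. A $\G_0$-valued differential that is orthogonal to $\fr$ at $P_1$ lies in $\fs\,dt$, and so vanishes. By Serre duality, $H^1(\cN[a_0,b])=0$ for some $a_0<a$.

Form the model of level $(n,n)$, with $n$ large. The sheaves $\cN[j,b]$, for $a_0\le j\le a$, are defined over the whole model, and $\tD_1$ maps $\cN[j,b]$ into $\cN[j-1,b]$. Suppose that $H^0(\cN[a,b])\ne0$ at the generic point. As in Step 3, $\dim H^0(\cN[j,b])$ then increases each time $j$ decreases by one. The Euler characteristic increases by exactly one, so $\dim H^1$ does not change. Hence $H^1(\cN[a,b])=0$, which gives $\chi(\cN[a,b])>0$, a contradiction.
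\end{proof}

For type $A_1$ with $g\le2$, take level $(0,0)$. Use Iwahori subalgebras at $6-3g$ further points, and lattices with $\nu=0$ elsewhere. Then $\chi(\cN)=-5$.

For type $A_2$, take level $(-1,-1)$. Use maximal parahoric subalgebras at the other branch points, and lattices with $\nu=0$ elsewhere. Then $-\chi(\cN)$ is $-3$, $2$, $5$ or $7$. At an unbranched point, the parahoric subalgebra that fixes a line or a flag adds $2$ or $3$ to this number. So in the first three cases we can again arrange that $\chi(\cN)=-5$.

In these six families $\cN^+$ is $\cN[-1,-1]$ or $\cN[-2,-2]$, and $\chi(\cN^+)=-1$. Lemma \ref{maxrank} provides a model $\cS$ of dimension $5$. Write $\Delta_1+\Delta_2=\ker\theta$. The form $d\theta$ vanishes on $\Delta_1\times\Delta_2$. It does not vanish on either $\Delta_i$, since otherwise $\ker\theta$ would be invariant under the bracket-generating distribution $\Delta_i$. So $\theta$ is a contact form at a generic point, and $\cS$ is a hyperbolic \MA/ system.

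In the last family $\chi(\cN)=-7$ and $\chi(\cN[-3,-3])=-1$. Lemma \ref{maxrank} provides a model of dimension $7$ with $H^0(\cN[-3,-3])=0$. The distribution $\Delta_i'=\Delta_i+[\Delta_i,\Delta_i]$ is the image of $\fl_{\ge-3}/\fp$, so $\Delta_1'+\Delta_2'$ has rank $6$. Write it as $\ker\theta$.

By \eqref{filt}, $d\theta$ vanishes on $\Delta_1'\times\Delta_2'$. As before, it is nonzero on each $\Delta_i'$. Its kernel there is a line $L_i$, which lies in the isotropic plane $\Delta_i$. So $\theta$ defines a contact structure on the $5$-dimensional leaf space of $L_1+L_2$. The distribution $\Delta_1+\Delta_2$ maps $\cS$ to the bundle of Lagrangian planes of this contact structure, which is locally the space of $2$-jets of functions of two variables. The map is an immersion, because $[L_i,\Delta_i]$ spans $\Delta_i'$ modulo $\Delta_i$. Its image is a hyperbolic second-order equation with characteristic distributions $\Delta_1,\Delta_2$. This completes the proof of Theorem \ref{thm3}. \qed

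\subsection{Summary}
The seven families are listed below. The column headed ``Moduli'' gives the dimension of the space of spectral data, which by Theorem \ref{thm2} is the space of B\"acklund classes.

\bigskip
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
$\g$ & $g$ & $\beta$ & Genus of $\Sigma'$ & Moduli & \MA/ & $u_{xy}=f$\\ \hline
$\fsl_2$ & 0 & -- & 0 & 0 & yes & sine-Gordon\\
$\fsl_2$ & 1 & -- & 1 & 2 & yes & not excluded\\
$\fsl_2$ & 2 & -- & 2 & 5 & yes & no\\
$\fsl_3$ & 0 & 2 & 0 & 0 & yes & Tzitz\'eica\\
$\fsl_3$ & 0 & 4 & 1 & 1 & yes & no\\
$\fsl_3$ & 1 & 2 & 2 & 2 & yes & no\\
$\fsl_3$ & 0 & 6 & 2 & 3 & no & no\\ \hline
\end{tabular}
\end{center}
\bigskip

In particular, no \BT/ links an equation in the last family to a \MA/ equation that has an essential Lax pair.

\section{Concluding Remarks}

\begin{enumerate}
\item The construction in \S4.4 also produces parametric auto-\BT/s. Choose a generic point $Q\in\Sigma$. Change the stalk of $\cL$ at $Q$ by $\exp(\ad c\,t^{-1}e)$, where $t$ is a coordinate at $Q$, $e$ is nilpotent and $c$ is small. The result is a small locally trivial deformation of $\cL$, so it lies in the image of $\Phi$. Thus \S4.4 applies with $\Mbar=M$, and gives a family of transformations with parameter $Q$.

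\item The bound in Theorem \ref{thm1}(iii) is attained by the affine Toda system of type $A_{2p}^{(2)}$, which has $p$ unknown functions and a Lax pair in $\fsl_{2p+1}$ \cite{DS}. For $p\ge2$ the poles may move with the point of $M$, as they do for the Ernst equation. It would be interesting to extend Theorem \ref{thm2} to these systems, using \eqref{cond} to list the possible local structures.

\item We have assumed that the parameter occurs in a simple Lie algebra. This leaves out families in which it occurs only in a solvable part, as it does for linear equations. We have also not shown that a higher symmetry, or a single auto-\BT/, forces the existence of an essential Lax pair. Those are the steps that separate Theorem \ref{thm3} from a full answer to the questions in \cite{CI}.

\item The equations of \S5.2 are defined on moduli spaces of bundles. We have not computed their coordinate expressions or their real forms. The last three families in the table seem especially worth writing out.
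\end{enumerate}

\end{document}
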